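\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ang}{\triangleright}
\newcommand{\mn}{\medskip\noindent}
\newcommand{\bn}{\bigskip\noindent}
\newcommand{\sn}{\smallskip\noindent}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Irr}{{\mathrm{Irr}}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}
\begin{center}
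{\bf\Large Covariant Differential Calculi Given by Spectral Triples:
A Rigidity Theorem for Compact Quantum Groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\sn
{\bf Abstract:} Let $\A$ be the Hopf $\ast$-algebra of a compact matrix quantum
group. We show that a finite dimensional left-covariant differential calculus
on $\A$ can be given by a finitely summable equivariant spectral triple if and
only if $\A$ has a Hopf $\ast$-subalgebra of finite index which is a cocycle
twist of the coordinate algebra of a compact Lie group. For bicovariant calculi
no summability assumption is needed. The proof rests on quantum versions of
Kleiner's theorem on harmonic functions and of Bieberbach's theorem on groups of
Euclidean motions.

\bn
{\bf 0. Introduction}\\
There are two established ways of doing differential geometry on a compact
quantum group. Woronowicz [W] starts from a covariant bimodule of one-forms of
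finite rank. Connes [C] starts from a spectral triple and takes as one-forms the
operators $a[D,b]$. Schm\"udgen asked how the two are related. He showed that the
distinguished calculi on $SU_q(2)$ do not come from spectral triples [S1]. He
also showed that every finite dimensional left-covariant $\ast$-calculus on a
compact quantum group has a faithful commutator representation, provided the
commutators may be unbounded [S2].

Equivariant spectral triples were later found on $SU_q(2)$ [CP], [DLSSV] and on
all $q$-deformed compact Lie groups [NT1], but without reference to a finite
dimensional calculus. Both requirements are met at once on some quantum
homogeneous spaces [DS], and on compact Lie groups and their toric deformations
[CL]. In this paper we determine the compact quantum groups which meet both.
Up to finite index they are the twists of classical groups. More precisely, for
the Hopf $\ast$-algebra $\A$ of a compact matrix quantum group the following
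conditions are equivalent (Theorem 10).

\sn
{\it (i) Some finite dimensional left-covariant calculus on $\A$ is given by a
finitely summable equivariant spectral triple.\\
(ii) Some finite dimensional bicovariant calculus on $\A$ is given by an
equivariant spectral triple.\\
(iii) $\A$ has a Hopf $\ast$-subalgebra of finite index which is a twist of
$\cO(K)$ for a compact Lie group $K$.}

\sn
Nothing is assumed about the fusion rules, the antipode or a braiding of $\A$,
and no real structure or order one condition is imposed. The Lie group $K$ is
reconstructed from the calculus.

The proof has three parts. First, the spectral triple yields a proper cocycle
with values in a finite dimensional Hilbert space, and this forces $\A$ to be of
Kac type (Propositions 2 and 3). Secondly, if $\A$ is of Kac type and has
polynomial growth, its harmonic functionals of linear growth form a finite
dimensional space (Theorem 4). This allows us to replace a left-covariant
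calculus by a bicovariant one (Proposition 6). Thirdly, the braiding of the
resulting calculus is a symmetry (Theorem 7). From this we obtain both a Dirac
operator (Proposition 8) and the group $K$ (Theorem 9).

Several ideas are taken from elsewhere. Theorem 4 is modelled on Kleiner's
theorem for groups [K], see also [ST], and the choice of scale in its proof
follows Li [L]. Proper cocycles on quantum groups were studied in [DFSW], their
categorical version in [PSV], and Dirac operators built from cocycles in [CFK].
Lemma 1 and the first step of Proposition 3 are related to results of So\l tan
[So]. Theorem 9 uses the classical Bieberbach theorem, the Doplicher--Roberts
theorem [DR] and the finiteness theorem for Q-systems [IK].

Three examples are given in Section 6. The last one shows that equivariance
cannot be omitted. We do not know whether summability can be omitted in (i).

\bn
{\bf 1. Preliminaries}\\
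Throughout, $\A$ is a finitely generated $CQG$ algebra with Haar state $h$, and
$\|a\|_2=h(a^*a)^{1/2}$. General references are [KS] and [NT2]. The letter $C$
denotes positive constants. Let $\cC$ be the $C^*$-tensor category of finite
dimensional unitary right corepresentations, and let $\Irr$ be the set of its
irreducible classes. An object $U$ has dimension $d_U$, matrix
$u^U\in B(U)\otimes\A$, character $\chi_U$ and coefficient space $\A_U$. For a
functional $f$ on $\A$ we put $f_U=(\id\otimes f)(u^U)$ and
$f\ang a=a_{(1)}f(a_{(2)})$. We call $f$ {\it bounded} if
$\sup_U\|f_U\|<\infty$.

Let $\varrho=\varrho_U>0$ be the Woronowicz operator. It is natural and
multiplicative in $U$, it satisfies $\Tr\varrho=\Tr\varrho^{-1}$, and the vectors
$$
R=\sum_i\varrho^{1/2}e_i\otimes\bar e_i\in U\otimes\bar U,\qquad
\bar R=\sum_i\bar e_i\otimes\varrho^{-1/2}e_i\in\bar U\otimes U
$$
are invariant. Consequently $S(f)_U=\varrho^{1/2}(f_{\bar U})^t\varrho^{-1/2}$.
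We say that $\A$ is of {\it Kac type} if $\varrho=1$. Then $h$ is a trace and
$S^2=\id$.

Fix a self-conjugate corepresentation $u$ of dimension $N$ whose entries generate
$\A$. Put $\chi=\chi_u=\chi^*$ and $T=N-\chi$, so that
\begin{equation}\label{T}
2T=\sum_{i,j}(u_{ij}-\delta_{ij})^*(u_{ij}-\delta_{ij}).
\end{equation}
For $U\in\Irr$ let $\ell(U)$ be the least $n$ with $U\subset u^{\otimes n}$. Put
$V(n)=\sum_{\ell(U)\le n}d_U^2$. We say that $\A$ has {\it polynomial growth} if
$V(n)\le Cn^p$ for some $p\ge1$ and all $n\geq1$.

A Hopf $\ast$-subalgebra $\B\subseteq\A$ has {\it finite index} if $\A$ is a
finitely generated $\B$-module. Equivalently, there are $U_1,\dots,U_k\in\cC$
such that every $U\in\Irr$ is contained in some $U_j\otimes U'$ with $U'$ a
corepresentation of $\B$. We call $\B$ a {\it twist} of $\cO(K)$ if its category
of corepresentations is unitarily monoidally equivalent to $\Rep K$. Such an
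equivalence preserves dimensions, because $\B$ is then of Kac type (see the proof
of Theorem 10). So $\B$ is a deformation of $\cO(K)$ by a unitary 2-cocycle. The
group $K$ need not be connected.

A {\it spectral triple} $(\A,\Hh,D)$ consists of a $\ast$-representation of $\A$
on a Hilbert space $\Hh\ne0$ and a self-adjoint operator $D$ with compact
resolvent, such that $\A$ preserves the domain of $D$ and all $[D,a]$ are bounded.
It is {\it finitely summable} if $(1+D^2)^{-p/2}$ is of trace class for some $p$.
It is {\it equivariant} if $\Hh$ carries a unitary left corepresentation which
implements the coaction $\Delta$ and commutes with $D$. In that case the
fundamental theorem of Hopf modules gives $\Hh=L^2(\A,h)\otimes\K$, where $\K$ is
the space of invariant vectors and $\A$ acts on the first factor.

For an equivariant triple, $\Gamma_D=\mathrm{Lin}\{a[D,b]\}$ with $da=i[D,a]$ is
a left-covariant first order differential $\ast$-calculus (FODC). A FODC $\Gamma$
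is {\it given by} the triple if $\Gamma\cong\Gamma_D$. In the terminology of [S2],
$D$ then provides a faithful commutator representation of $\Gamma$. The calculus
$\Gamma_D$ is finite dimensional if and only if it is finitely generated as a
left $\A$-module.

Let $H$ be a right $\A$-module. A {\it cocycle} is a linear map $\eta:\A\to H$
with
$$
\eta(ab)=\varepsilon(a)\eta(b)+\eta(a)b .
$$
An example is the coboundary $\partial v(a)=va-\varepsilon(a)v$. The functionals
obtained by composing $\eta$ with linear forms are the {\it coefficients} of
$\eta$. Define $\pi_U$ on $U\otimes H$ and $\eta_U:U\to U\otimes H$ by
$\pi_U(x\otimes\xi)=x_{(0)}\otimes\xi x_{(1)}$ and
$\eta_U(x)=x_{(0)}\otimes\eta(x_{(1)})$. They are natural in $U$. Omitting
identity legs, we have
\begin{equation}\label{coc}
\pi_{U\otimes V}=\pi_V\pi_U,\qquad \eta_{U\otimes V}=\eta_V+\pi_V\eta_U .
\end{equation}
We call $H$ and $\eta$ {\it unitary} if $H$ has a scalar product for which all
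$\pi_U$ are unitary. For $\A$ of Kac type this means
$\langle\xi a,\xi'\rangle=\langle\xi,\xi'a^*\rangle$. For a unitary cocycle,
(\ref{coc}) gives $\|\eta_U\|\le C\ell(U)$. We put
$\psi_\eta(U)=d_U^{-1}\Tr(\eta_U^*\eta_U)$ and call $\eta$ {\it proper} if
$\psi_\eta\to\infty$ on $\Irr$.

Suppose in addition that $H$ is a unitary corepresentation, and let
$c_U:H\otimes U\to U\otimes H$ be the flip followed by $\pi_U$. If all $c_U$ are
intertwiners, then $H$ is a {\it Yetter--Drinfeld module}, that is, an object of
the Drinfeld centre of $\cC$. If all $\eta_U$ are intertwiners too, we call $\eta$
{\it bicovariant}. Then $\eta_U^*\eta_U=\psi_\eta(U)1$ for $U\in\Irr$. So
(\ref{coc}) and $\eta_{U\otimes\bar U}R=0$ imply
\begin{equation}\label{tri}
\psi_\eta(\bar U)=\psi_\eta(U),\qquad
\psi_\eta(U'')^{1/2}\le\psi_\eta(U)^{1/2}+\psi_\eta(U')^{1/2}
\end{equation}
for irreducible $U,U'$ and $U''\subset U\otimes U'$.

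\bn
{\bf 2. Left-covariant FODC given by spectral triples}\\
We begin with a criterion for unitarity.

\mn
{\bf Lemma 1.} {\it A finite dimensional right $\A$-module $H$ whose matrix
coefficients are bounded functionals is unitary for some scalar product.}

\mn
{\bf Proof.} Let $\U$ be the unital $\ast$-subalgebra of $\A^\circ$ generated by
the matrix coefficients. It is a bialgebra of bounded functionals. On $\U$
consider the states $\omega_U(x)=\Tr(\varrho^{-1}x_U)/\Tr\varrho^{-1}$. Let
$\omega$ be a convex combination of all $\omega_U$, $U\in\Irr$, with positive
weights. Then $\omega$ is faithful, and its convolution powers are again convex
combinations of the $\omega_U$. A weak limit point $m$ of their Ces\`aro means
satisfies $m*\omega=\omega*m=m$.

We claim that $m$ is faithful. Let $\mathcal N=\{x:m(x^*x)=0\}$. For
$x\in\mathcal N$, both $m\otimes\omega$ and $\omega\otimes m$ vanish on
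$\Delta(x^*x)$. Hence $\mathcal N$ is a subcoalgebra. If it is nonzero, it
contains the entries $x_{ij}$ of a matrix corepresentation of $\U$, and
$\sum_kS(x_{1k})x_{k1}=1$. The formula for $S$ in Section 1 gives
$\omega_U(S(x)S(x)^*)\le\|x_{\bar U}\|^2$. By the Cauchy--Schwarz inequality,
$\sum_k\omega_U(x_{k1}^*x_{k1})$ is therefore bounded below by a positive number
independent of $U$. The same bound holds for $m$, which is a contradiction.

For $x\in\U$ put $y=(\id\otimes m)\Delta(x)$. Then
$(\id\otimes\omega)\Delta(y)=y$, so $m\otimes\omega$ vanishes on
$(\Delta(y)-y\otimes1)^*(\Delta(y)-y\otimes1)$. Thus $\Delta(y)=y\otimes1$, and so
$y=m(x)1$. Let $\pi\in\U\otimes B(H)$ be the matrix of the module. It follows that
$(m\otimes\id)(\pi^*\pi)$ is a positive definite matrix, and that every $\pi_U$ is
isometric for the scalar product which it defines. \qed

\medskip
Now let $(\A,\Hh,D)$ be an equivariant spectral triple such that $\Gamma_D$ is
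finite dimensional. Let $H$ be the space of left-invariant forms, with basis
$\omega_1,\dots,\omega_n$. These are bounded operators which commute with the
corepresentation. As for any left-covariant FODC ([KS], 14.1),
\begin{equation}\label{da}
da=\sum_k(X_k\ang a)\omega_k,\qquad \omega_ka=\sum_j(f^k_j\ang a)\omega_j .
\end{equation}
The space $H$ is a right module with $\omega_k\cdot a=\sum_jf^k_j(a)\omega_j$, and
$\eta(a)=\sum_kX_k(a)\omega_k$ is a cocycle. Its coefficients form the quantum
tangent space of $\Gamma_D$.

\mn
{\bf Proposition 2.} {\it The cocycle $\eta$ is unitary for some scalar product on
$H$, and the least eigenvalue of $\eta_U^*\eta_U$ tends to infinity on $\Irr$. If
the triple is finitely summable, then $\A$ has polynomial growth.}

\mn
{\bf Proof.} By (\ref{da}),
$(u^U)^*(1\otimes\omega_k)u^U=\sum_j(f^k_j)_U\otimes\omega_j$. The left side has
norm $\|\omega_k\|$. Hence the $f^k_j$ are bounded and Lemma 1 applies. We may
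take the $\omega_k$ orthonormal.

The space $\K\neq0$ reduces $D$, so it contains a unit vector $\xi$ with
$D\xi=s\xi$. Since $\omega_k\xi\in\K$, we get
\begin{equation}\label{est}
\|(D-s)a\xi\|^2=\|[D,a]\xi\|^2\le C\sum_k\|X_k\ang a\|_2^2,\qquad
\|a\xi\|=\|a\|_2 .
\end{equation}
Let $U\in\Irr$ and $a=\langle x',u^Ux\rangle$. By the orthogonality relations,
$\|a\|_2=\kappa\|x\|$ with $\kappa$ depending only on $x'$, and
$\sum_k\|X_k\ang a\|_2^2=\kappa^2\|\eta_Ux\|^2$. The vector $a\xi$ lies in the
isotypic component of $\Hh$ belonging to $U$. These components are orthogonal and
reduce $D$. As $D$ has compact resolvent, the distance from $s$ to the spectrum
of $D$ on the $U$-component tends to infinity. So (\ref{est}) gives the first
assertion.

The space $\sum_{\ell(U)\le n}\A_U\xi$ has dimension $V(n)$. On it,
$\|(D-s)a\xi\|\le Cn\|a\xi\|$ by (\ref{est}). Hence $|D-s|$ has at least $V(n)$
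eigenvalues in $[0,Cn]$. This gives the second assertion. \qed

\mn
{\bf Proposition 3.} {\it Suppose $\A$ has a finite dimensional unitary cocycle
$\eta$ such that $\eta_U$ is injective for all but finitely many $U\in\Irr$. Then
$\A$ is of Kac type.}

\mn
{\bf Proof.} Let $t$ denote transposition in the first leg. It preserves the
Hilbert--Schmidt norm. Applying (\ref{coc}) to the invariant vectors $R$ and
$\bar R$ gives
\begin{gather*}
(\pi_{\bar U}^*)^t=\varrho^{-1/2}\pi_U\varrho^{1/2},\\
(\pi_{\bar U}^*\eta_{\bar U})^t=-\varrho^{-1/2}\eta_U\varrho^{1/2},\qquad
(\eta_{\bar U})^t=-\varrho^{1/2}\pi_U^*\eta_U\varrho^{-1/2}.
\end{gather*}
Thus $\varrho^{-1/2}\pi_U\varrho^{1/2}$ has the Hilbert--Schmidt norm of a unitary
and a determinant of modulus one. By the inequality between arithmetic and
geometric means it is unitary. Hence $\pi_U$ commutes with $\varrho$, for every $U$.

Let $p_\lambda$ be the eigenprojections of $\varrho$. The other two identities
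compute the Hilbert--Schmidt norm of $p_\lambda(\eta_{\bar U})^tp_\mu$ in two ways.
They give $(\mu/\lambda)^{1/2}$ and $(\lambda/\mu)^{1/2}$ times that of
$p_\lambda\eta_Up_\mu$. So $\eta_U$ commutes with $\varrho$ as well.

Let $U\in\Irr$, and let $p$ be the projection for the least eigenvalue of
$\varrho$, which is at most $1$. Then $\eta_{U\otimes\bar U}(p\otimes1)R=0$. So
$(p\otimes1)R$ lies in isotypic components from a finite set independent of $U$.
The map $x\mapsto(x\otimes1)R$ intertwines $x\mapsto u^U(x\otimes1)(u^U)^*$ with
the coaction on $U\otimes\bar U$. Hence the projection $y=u^U(p\otimes1)(u^U)^*$
belongs to $B(U)\otimes E$ for a fixed finite dimensional space $E\subset\A$.
Expanding $y$ in an orthonormal basis of $E$, we obtain
$$
1=\|y\|^2\le C\|(\id\otimes h)(y^*y)\|=C\Tr(\varrho p)/\Tr\varrho
\le Cd_U/\Tr\varrho .
$$
So $\Tr\varrho_U\le Cd_U$ for all $U\in\cC$. Taking tensor powers gives
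$\Tr\varrho_U\le d_U$. Since $\Tr\varrho=\Tr\varrho^{-1}$, this forces
$\varrho=1$. \qed

\bn
{\bf 3. Harmonic functionals and bicovariant FODC}\\
In this section $\A$ is of Kac type. A functional $f$ is {\it harmonic} if
$f(Ta)=0$ for all $a\in\A$. It has {\it linear growth} if
$\|f_U\|\le C(1+\ell(U))$ on $\Irr$.

\mn
{\bf Theorem 4.} {\it If $\A$ is of Kac type and has polynomial growth, then the
space of harmonic functionals of linear growth is finite dimensional.}

\mn
{\bf Proof.} Let $V(n)\le Cn^p$. Write a functional as $f=h(x^*\,\cdot\,)$ with a
formal series $x=\sum_nx_n$, $x_n\in\sum_{\ell(U)=n}\A_U$. Put
$Q_R(x)=\sum_{n\le R}\|x_n\|_2^2$. Harmonicity means $Tx=0$, and linear growth
implies $Q_R(x)=O(R^{p+2})$. Left multiplication by $\chi$ has norm at most $N$
and changes $n$ by at most one.

For an integer $r\geq1$ let $E\in\A''$ be the spectral projection of $T$ for
$[0,1/(8r^2)]$. We first show that
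\begin{equation}\label{nash}
h(E)\le4/V(r).
\end{equation}
Let $\xi=E\hat1\in L^2(\A,h)$. By (\ref{T}),
$\|(u-1)(y\otimes\xi)\|\le\|y\|\,\|\xi\|/(2r)$ for $y\in\C^N$. Telescoping the
product $u^{\otimes n}$ gives $\|(u^U-1)(y\otimes\xi)\|\le\|y\|\,\|\xi\|/2$ if
$\ell(U)\le r$. So the convex combination
$m=V(r)^{-1}\sum_{\ell(U)\le r}d_U\chi_U$ of the elements $\chi_U/d_U$ satisfies
$\|m\xi\|\ge\|\xi\|/2$. Since $h$ is a trace, $\|m\xi\|\le\|m\|_2=V(r)^{-1/2}$.
This proves (\ref{nash}).

Let $\phi_n=1$ for $n\le R$, let $\phi_n=0$ for $n\ge2R$, and interpolate linearly.
Put $\phi x=\sum\phi_nx_n$. If $Tx=0$, then
\begin{align*}
\langle\phi x,T\phi x\rangle
&=\langle\phi x,T\phi x\rangle-\operatorname{Re}\langle\phi^2x,Tx\rangle\\
&=\sum_n(\phi_{n+1}-\phi_n)^2\operatorname{Re}\langle x_{n+1},\chi x_n\rangle
\le NR^{-2}Q_{2R}(x).
\end{align*}
Therefore
\begin{equation}\label{poin}
Q_R(x)\le\|\phi x\|_2^2\le\|E\phi x\|_2^2+8N(r/R)^2Q_{2R}(x).
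\end{equation}
The squared Hilbert--Schmidt norm of $E\phi$ on $L^2(\A,h)$ is at most
$V(2R)h(E)$. Indeed, the elements $d_U^{1/2}u^U_{ij}$ are orthonormal and
$\sum_{i,j}u^U_{ij}(u^U_{ij})^*=d_U$.

Consider a $k$-dimensional space of harmonic functionals of linear growth. On it
$Q_R$ is positive definite for large $R$. Summing (\ref{poin}) over a
$Q_{2R}$-orthonormal basis and using (\ref{nash}) yields
\begin{equation}\label{trace}
\Tr(Q_{2R}^{-1}Q_R)\le4V(2R)/V(r)+8Nk(r/R)^2 .
\end{equation}
Fix an integer $l$ with $8N4^{-l}\le2^{-3(p+2)-1}$. Take $R=2^j$ and $r=2^{j-l}$,
and put
$$
a_j=\log_2\frac{V(2R)}{V(r)},\qquad b_j=\frac1k\log_2\frac{\det Q_{2R}}{\det Q_R}.
$$
These numbers are nonnegative. By telescoping, their Ces\`aro means have upper
limits at most $(l+1)p$ and $p+2$, respectively. So there is a $j$ with
$a_j\le3(l+1)p$ and $b_j\le3(p+2)$. The left side of (\ref{trace}) is at least
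$k2^{-b_j}$. Hence $k2^{-3(p+2)-1}\le4\cdot2^{3(l+1)p}$, which bounds $k$. \qed

\medskip
A cocycle is called {\it harmonic} if $\eta(T)=0$. Then $\eta(Ta)=\eta(T)a=0$, so
its coefficients are harmonic functionals.

\mn
{\bf Lemma 5.} {\it Let $\eta$ be a unitary cocycle with values in $H$.\\
(i) If $\dim H<\infty$, there is a unique $v\in HT$ such that $\eta-\partial v$ is
harmonic.\\
(ii) If $\eta$ is harmonic and $\sup_U\|\eta_U\|<\infty$, then $\eta=0$.\\
(iii) If $\eta$ is harmonic and $\dim H<\infty$, every bounded coefficient of
$\eta$ is zero.}

\mn
{\bf Proof.} (i): By (\ref{T}), the kernel of the self-adjoint operator $T$ on $H$
consists of the invariant vectors. For such a vector $\xi$, the functional
$\langle\xi,\eta(\cdot)\rangle$ vanishes on $(\ker\varepsilon)^2$, which contains
$T$. So $\eta(T)=vT$ for a unique $v\in HT$.

(ii): We have $\eta(\chi^n)=0$ for all $n$, so the partial trace of
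$\eta_{u^{\otimes n}}$ vanishes. Hence (\ref{coc}) gives
$\psi_\eta(u^{\otimes n})=n\psi_\eta(u)$. Thus $\eta_u=0$, and so $\eta=0$.

(iii): The vectors $\xi$ for which $\langle\xi,\eta(\cdot)\rangle$ is bounded form
a submodule, because
$\langle\xi b^*,\eta(a)\rangle=\langle\xi,\eta(ab)\rangle
-\varepsilon(a)\langle\xi,\eta(b)\rangle$.
Apply (ii) to the component of $\eta$ in this submodule. \qed

\medskip
Next we average a unitary cocycle $\eta$ over the adjoint coaction
$\mathrm{ad}(a)=a_{(2)}\otimes S(a_{(1)})a_{(3)}$. Give $\tilde H=H\otimes\A$ the
scalar product defined by $h$ and the coaction $\id\otimes\Delta$, and put
$$
(\xi\otimes x)a=\xi a_{(2)}\otimes S(a_{(1)})xa_{(3)},\qquad
\tilde\eta=(\eta\otimes\id)\circ\mathrm{ad}.
$$
Then $\tilde H$ is a Yetter--Drinfeld module, and it is unitary because $\A$ is of
Kac type. The map $\tilde\eta$ is a bicovariant cocycle. It is harmonic if $\eta$
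is, since $\mathrm{ad}(T)=T\otimes1$. From $\tilde\eta_U=(u^U)^*\eta_Uu^U$ we get
$\psi_{\tilde\eta}=\psi_\eta$. In particular, (\ref{tri}) holds for every unitary
cocycle.

A {\it real structure} for $\eta$ is an antiunitary involution $J$ of $H$ with
$J(\xi a)=(J\xi)S(a)^*$ and $J\eta(a)=\eta(S(a)^*)$. For bicovariant $\eta$ we also
require that $J\otimes\ast$ intertwines the coaction. A cocycle will be called
{\it reduced} if it is finite dimensional, unitary, bicovariant, harmonic and
surjective, and has a real structure.

\mn
{\bf Proposition 6.} {\it Let $\eta$ be a finite dimensional unitary cocycle.
Suppose that $\A$ has polynomial growth, or that the coefficients of $\eta$ form
the quantum tangent space of a bicovariant $\ast$-calculus. Then there is a reduced
cocycle $\eta'$ with $\psi_{\eta'}^{1/2}\ge\psi_\eta^{1/2}-C$.}

\mn
{\bf Proof.} The conjugate space $\bar H$ is a unitary module with
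$\bar\xi a=\overline{\xi S(a)^*}$, and $\bar\eta(a)=\overline{\eta(S(a)^*)}$ is a
cocycle. Replacing $\eta$ by $\eta\oplus\bar\eta$, we may assume that $\eta$ has a
real structure $J$. In the second case this does not change the space of
coefficients, which is $\ast$-invariant.

Choose $v$ by Lemma 5(i). Then $Jv=v$, because $S(T)^*=T$. Let
$\eta'=\tilde\eta-\partial(v\otimes1)$ be the average of $\eta-\partial v$, and
regard it as a map onto its range. The range is a Yetter--Drinfeld submodule of
$\tilde H$. The cocycle $\eta'$ is bicovariant and harmonic, it has the real
structure $J\otimes\ast$, and it satisfies the estimate. It remains to see that the
range is finite dimensional.

In the first case this follows from Theorem 4, since the coefficients of $\eta'$
are harmonic and of linear growth. In the second case the quantum tangent space is
ad-invariant, so it contains the coefficients of $\tilde\eta$. Hence
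$H'=\tilde\eta(\A)$ is finite dimensional. The component of $\eta'$ orthogonal to
$H'$ is a harmonic coboundary, which vanishes by Lemma 5(ii). \qed

\bn
{\bf 4. The braiding and the Dirac operator}\\
In this section $\A$ is of Kac type and $\eta$ is a reduced cocycle. We write
$\psi=\psi_\eta$ and $c=c_H$; the latter is Woronowicz's braiding. Let
$e_1,\dots,e_n$ be an orthonormal basis of $H$ fixed by $J$, and write
$\eta=\sum_kX_k(\cdot)e_k$ and $e_ka=\sum_jf^k_j(a)e_j$. The functionals $X_k$ and
$f^k_j$ are hermitean, and so are the matrix elements of the corepresentation $H$.
Therefore $r=\sum_ke_k\otimes e_k$ is a morphism $\C\to H\otimes H$ of
Yetter--Drinfeld modules, and it makes $H$ self-dual. With
$$
\eta^{(2)}_U=(\eta_U\otimes1)\eta_U=\sum_{k,l}(X_kX_l)_U\otimes e_k\otimes e_l
$$
we have $r^*\eta^{(2)}_U=\psi(U)$ for $U\in\Irr$. Naturality of $\eta$ with respect
to the intertwiner $\eta_U$, together with (\ref{coc}), gives the quantum Lie
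bracket relation
\begin{equation}\label{lie}
(1-c)\eta^{(2)}_U=\eta_H\eta_U .
\end{equation}
Here and below, $c$, $r^*$ and $\eta_H$ act on the $H$-legs.

\mn
{\bf Theorem 7.} {\it We have $c^2=1$, and $\eta_H:H\to H\otimes H$ is a morphism
of Yetter--Drinfeld modules. The full $C^*$-tensor subcategory $\mathcal Z$ of the
Drinfeld centre generated by $H$ is equivalent, as a symmetric category, to
$\Rep L$ for a closed subgroup $L\subseteq O(\fh)$ of the orthogonal group of a
Euclidean space $\fh$. Under this equivalence $H=\fh_\C$, and $r$ is the metric
tensor.}

\mn
{\bf Proof.} Naturality of $\eta$ with respect to $c_U$ and (\ref{coc}) give
$$
(1\otimes\eta_H)c_U+(1\otimes c)(\eta_U\otimes1)c_U
=(c_U\otimes1)(1\otimes\eta_U)+(c_U\otimes1)(1\otimes c_U)(\eta_H\otimes1).
$$
Naturality of the half-braiding with respect to $\eta_U$ gives
$$
(\eta_U\otimes1)c_U=(1\otimes c)(c_U\otimes1)(1\otimes\eta_U).
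$$
Combining the two, we obtain
\begin{equation}\label{sym}
\big(1\otimes(c-c^{-1})\big)(\eta_U\otimes1)c_U
=(c_U\otimes1)(1\otimes c_U)(\eta_H\otimes1)-(1\otimes\eta_H)c_U .
\end{equation}
The right side has norm at most $2\|\eta_H\|$. So for $\xi\in H$ and
$\zeta\in H\otimes H$, the coefficient
$a\mapsto\langle\zeta,(c-c^{-1})(\eta(a)\otimes\xi)\rangle$ is bounded. It vanishes
by Lemma 5(iii). As $\eta$ is surjective, $c=c^{-1}$. Then the right side of
(\ref{sym}) is zero, which is the assertion about $\eta_H$.

Thus $\mathcal Z$ is a rigid symmetric $C^*$-tensor category. By [DR] it is the
category of representations of a compact group, with the sign rule given by a
central involution $\theta$, and $cr=(1\otimes\theta)r$. Let $H^-$ be the summand
of $H$ on which $\theta=-1$. The component $\eta^-$ of $\eta$ in $H^-$ is again
reduced. Contracting (\ref{lie}) for $\eta^-$ with $r^*$ gives
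$2\psi_{\eta^-}\le C\psi_{\eta^-}^{1/2}$. So $\eta^-$ is bounded, and $H^-=0$ by
Lemma 5(ii). Hence $\theta=1$. The tensor $r$ defines the real form $\fh$, and the
group acts faithfully on it because $H$ generates $\mathcal Z$. \qed

\medskip
Let $W\in\mathcal Z$ correspond to the exterior algebra of $\fh_\C$. Let
$\gamma:H\otimes W\to W$ correspond to Clifford multiplication, that is, to the sum
of exterior and interior multiplication. The usual identities hold in $\Rep L$,
hence in $\mathcal Z$:
\begin{equation}\label{cliff}
\gamma^*=(1\otimes\gamma)(r\otimes1),\qquad
\gamma(1\otimes\gamma)\big((1+c)\otimes1\big)=2\,r^*\otimes1 .
\end{equation}
So the operators $\gamma_k=\gamma(e_k\otimes\cdot)$ on $W$ are self-adjoint. They
are linearly independent, because the corresponding morphism $H\to W\otimes\bar W$
is injective. On $\A\otimes W\subset L^2(\A,h)\otimes W$ we define
$$
D=\sum_k(X_k\ang\,\cdot\,)\otimes\gamma_k .
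$$
This is the operator of [S2], Section 2, with the $\gamma_k$ in place of the
elementary symmetric matrices used there.

\mn
{\bf Proposition 8.} {\it Suppose that $\eta$ is reduced and proper. Then the
closure of $D$ defines an equivariant spectral triple, and $\Gamma_D$ is the
bicovariant FODC with quantum tangent space $\mathrm{Lin}\{X_k\}$. On
$\A_U\otimes W$ we have $D^2=\psi(U)+O(\psi(U)^{1/2})$, uniformly in $U\in\Irr$.}

\mn
{\bf Proof.} The operator $D$ commutes with the left regular corepresentation. On
$\A_U\otimes W$ it is a multiple of the self-adjoint matrix
$D_U=\sum_k(X_k)_U\otimes\gamma_k$. By (\ref{lie}),
$\eta^{(2)}_U=\frac12(1+c)\eta^{(2)}_U+\frac12\eta_H\eta_U$. So (\ref{cliff}) gives
$$
D_U^2=\gamma(1\otimes\gamma)(\eta_U^{(2)}\otimes1)
=\psi(U)+\tfrac12\gamma(1\otimes\gamma)(\eta_H\eta_U\otimes1).
$$
This proves the estimate and the compactness of the resolvent. The cocycle identity
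yields
$$
[D,a]=\sum_j(X_j\ang a)\Omega_j,\qquad
\Omega_j=\sum_k(f^j_k\ang\,\cdot\,)\otimes\gamma_k .
$$
The $\Omega_j$ are invariant, and they are bounded because $H$ is unitary. They are
linearly independent, since $\Omega_j$ restricts to $\gamma_j$ on $1\otimes W$. So
the $X_j$ span the quantum tangent space of $\Gamma_D$. This space is ad-invariant
because $\eta$ is bicovariant. \qed

\bn
{\bf 5. Reconstruction of the Lie group}\\
We now prove the quantum version of Bieberbach's theorem. Besides [DR] we use the
following known results.

\sn
(a) A discrete group of isometries of a Euclidean space has a subgroup of finite
index isomorphic to some $\Z^m$ ([Wo], 3.2).

\sn
(b) An object of a finitely generated rigid $C^*$-tensor category carries only
finitely many irreducible Q-system structures up to isomorphism [IK]. This is a
form of Ocneanu rigidity.

\sn
(c) Let $K_0$ be a compact group, and let $X$ be a simple object of a semisimple
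right module $C^*$-category over $\Rep K_0$. Then there is an ergodic
$K_0$-$C^*$-algebra $B$ with
$\Hom(X\otimes V,X\otimes V')=(B\otimes B(V,V'))^{K_0}$. This identification
respects composition, adjoints and tensoring on the right [DY].

\sn
We also use the standard facts on bimodules over Q-systems and on
equivariantization; see [EGNO], and [NY] for the unitary setting.

\mn
{\bf Theorem 9.} {\it Suppose that $\A$ is of Kac type and has a proper reduced
cocycle. Then $\A$ has a Hopf $\ast$-subalgebra of finite index which is a twist of
$\cO(K)$ for a compact Lie group $K$.}

\mn
{\bf Proof.} We keep the notation of Section 4.

\sn
{\it Step 1: the Lie algebra.} Let $\cC_1$ be the full $C^*$-tensor subcategory of
$\cC$ generated by $H$. The half-braiding between tensor powers of $H$ is natural in
the second variable for all morphisms of $\cC$. Since $c^2=1$, it is natural in the
first variable too. So $\cC_1$ is symmetric, and $\cC_1\simeq\Rep K_1$ for a closed
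subgroup $K_1\subseteq L$.

Let $x_k$ be an orthonormal basis of $\fh$. On $\Rep K_1$ the half-braiding is the
flip, so (\ref{coc}) shows that $\eta=i\sum_k\delta(x_k)\otimes x_k$ for a linear
map $\delta:\fh\to\mathrm{Lie}\,K_1$. Put $[x,y]=\delta(x)y$. By (\ref{lie}) and the
surjectivity of $\eta$, we have $(1+c)\eta_H=0$. Together with the skew-adjointness
of $\delta(x)$, this makes $\langle[x,y],z\rangle$ totally antisymmetric. Then
(\ref{lie}) says $[\delta(x),\delta(y)]=\delta([x,y])$.

Thus $\fh$ is a Lie algebra with an invariant scalar product, and
$\delta=\mathrm{ad}$. By Theorem 7, $L$ acts by automorphisms of $\fh$. Write
$\fh=\fs\oplus\fz$, with $\fs$ semisimple and $\fz$ the centre. Accordingly
$\eta=\eta^\fs\oplus\eta^\fz$ and $\psi=\psi^\fs+\psi^\fz$. The group $K_0$ of inner
automorphisms of $\fs$ is compact, contained in $K_1$ and normal in $L$. On
$\Rep(K_1/K_0)$ the cocycle vanishes. Since it is proper, $F=K_1/K_0$ is finite.

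\sn
{\it Step 2: removing the finite group.} Let $\M$ be the $C^*$-tensor category of
bimodules in $\cC$ over the Q-system $Q=C(F)\in\Rep F\subseteq\cC_1$. The bimodules
in $\Rep F$ form a copy of $\mathrm{Vec}_F$ in $\M$. The category $\cC$ is recovered
as the category of bimodules in $\M$ over $Q'=\bigoplus_{f\in F}f$.

Each $Y\in\mathcal Z$ gives an object $Y\otimes Q$ of the Drinfeld centre of $\M$,
with the same half-braiding. We denote it again by $Y$. The morphisms in $\M$ between
such objects are the $K_0$-equivariant maps, since $Q=C(K_1/K_0)$. So $\M$ contains
$\Rep K_0$ as a full tensor subcategory, generated by $\fs_\C$.

As $\eta_Q=0$, the maps $\eta_X$, $X\in\M$, are bimodule maps. They form a cocycle on
$\M$. For simple $X$ we have $\eta_X^*\eta_X=\psi(X)1$, and (\ref{tri}) holds for
$\psi$, $\psi^\fs$ and $\psi^\fz$. Each $U\in\Irr$ occurs in only finitely many
simple bimodules. Hence $\psi$ is proper on $\M$.

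\sn
{\it Step 3: a grading.} Objects of $\Rep(L/K_0)$ become multiples of the unit in
$\M$. Their half-braidings with a simple object $X$ form a unitary monoidal
automorphism of the forgetful functor, that is, an element $\rho(X)\in L/K_0$. In
particular, $\fz_\C$ is a multiple of the unit, so $\eta^\fz_X$ is a vector
$b(X)\in\fz$. By (\ref{coc}), a simple subobject $X''$ of $X\otimes X'$ satisfies
$$
\rho(X'')=\rho(X')\rho(X),\qquad b(X'')=b(X')+\rho(X')b(X).
$$
So $\deg X=(b(X),\rho(X))$ is a grading of $\M$, with the order of factors reversed.
Its values form a subgroup $\Sigma$ of $\fz\rtimes L/K_0$. It is trivial on
$\Rep K_0$, and $\psi(X)=\psi^\fs(X)+\|b(X)\|^2$. Note that
$L/K_0\subseteq\mathrm{Out}(\fs)\times O(\fz)$ and that $\mathrm{Out}(\fs)$ is finite.

\sn
{\it Step 4: there is a constant $C_0$ such that, for every simple $X$, some
$X\otimes V$ with $V\in\Rep K_0$ has a simple subobject with $\psi^\fs\le C_0$.}
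Let $B$ be as in (c). Then $\eta^\fs_X=i\sum_k\beta(x_k)\otimes x_k$ for an
equivariant linear map $\beta$ from $\fs$ to the skew-adjoint elements of $B$. By
(\ref{coc}), $\eta^\fs_{X\otimes V}$ corresponds in the same way to
$x\mapsto\beta(x)\otimes1+1\otimes x_V$.

Naturality of $\eta^\fs$ with respect to $t\in(B\otimes V)^{K_0}$ says that
$(\beta(x)\otimes1+1\otimes x_V)t=t\beta(x)$. Comparing this with the invariance of
$t$, we see that $[\beta(x),\cdot\,]$ is the derivation by which $x$ acts on the
entries of $t$. These entries span a dense subalgebra of $B$. In particular, $\beta$
is a Lie algebra homomorphism.

So $\beta$ integrates to a norm continuous unitary representation in $B$ of the
universal cover $\tilde K_0$, and this representation implements the action. It
generates a finite dimensional algebra, whose relative commutant is $B^{K_0}=\C$.
Hence $B=B(V_\lambda)$ for an irreducible $\tilde K_0$-module $V_\lambda$. Subobjects
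of $X\otimes V$ therefore correspond to submodules of $V_\lambda\otimes V$, and
$\psi^\fs$ is the Casimir operator.

Fix one irreducible $\tilde K_0$-module for each character of its finite centre. For
suitable $V\in\Rep K_0$, one of these occurs in $V_\lambda\otimes V$. This proves the
claim.

\sn
{\it Step 5: invertible objects.} By Step 4, each $\sigma\in\Sigma$ is the degree of
a simple object $X_\sigma$ with $\psi^\fs(X_\sigma)\le C_0$. Since $\psi$ is proper,
only finitely many $\sigma$ have translation part in a given ball. So $\Sigma$ acts on
$\fz$ with finite kernel and discrete image. By (a), $\Sigma$ is finitely generated and
virtually abelian.

The simple constituents $Y$ of $X_\sigma\otimes\bar X_\sigma$ have trivial degree and
satisfy $\psi(Y)\le4C_0$. So they lie in a finite set, and each has multiplicity at
most its categorical dimension. By (b), the Q-systems $X_\sigma\otimes\bar X_\sigma$
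fall into finitely many isomorphism classes.

Suppose those for $\sigma$ and $\sigma'$ are isomorphic to the same $A$. Then
$X_\sigma\otimes\,\cdot$ and $X_{\sigma'}\otimes\,\cdot$ are both equivalences of right
$\M$-module categories from $\M$ to the left $A$-modules. Hence
$X_{\sigma'}\cong X_\sigma\otimes g$ with $g$ invertible. It follows that the degrees of
invertible objects form a subgroup of finite index in $\Sigma$.

An invertible $g$ has $\eta^\fs_g=0$, because $\fs_\C$ has no $K_0$-invariant vector.
So only finitely many invertible objects have trivial degree. The group of invertible
objects therefore has a normal subgroup $\Lambda\cong\Z^m$ of finite index. We may
replace $\Lambda$ by any multiple $k\Lambda$, $k\geq1$.

\sn
{\it Step 6: a symmetric subcategory of $\M$.} We shrink $\Lambda$ three times.

First, the category $\M$ acts on the modules in Hilbert spaces over the finite
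dimensional $C^*$-algebra underlying $Q$. There are finitely many simple modules, so
we may assume that $\Lambda$ fixes one. Then the associator on $\Lambda$ is trivial,
and $\Lambda$ generates a copy of $\mathrm{Vec}_\Lambda$.

Secondly, we may assume that $\rho(\Lambda)$ has trivial image in $\mathrm{Out}(\fs)$.
Then $\rho(g)$, $g\in\Lambda$, fixes all $K_0$-invariant vectors in the tensor powers of
$\fs_\C$. So the half-braiding of these powers with $g$ is natural for all
$K_0$-equivariant maps. It induces unitaries $V\otimes g\to g\otimes V$ for
$V\in\Rep K_0$, multiplicative in $V$ and in $g$. The objects $g\otimes V$ with $V$
irreducible are simple and pairwise inequivalent, since $K_0$ has no nontrivial
characters. They generate a full tensor subcategory
$\cS\simeq\mathrm{Vec}_\Lambda\boxtimes\Rep K_0$ of $\M$.

The group $F$ acts on $\M$ by conjugation with the objects $f$, and this action
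preserves $\cS$. The half-braiding with $f$ identifies the conjugate of an object of
the Drinfeld centre with that object. Hence the action preserves the symmetry of
$\Rep K_0$ and the unitaries $V\otimes g\to g\otimes V$.

Thirdly, the symmetries of $\mathrm{Vec}_\Lambda$ with trivial signs form a torsor over
the group of alternating bicharacters of $\Lambda$. Fix one, say $\tau$, and write
$f\tau=\nu_f\tau$. Put $\nu=\prod_f\nu_f$ and $k=|F|$. Then $f\nu=\nu\nu_f^{-k}$. On
$k\Lambda$ define $\nu^{1/k}(kg,kg')=\nu(g,g')^k$. The symmetry $\nu^{1/k}\tau$ of
$\mathrm{Vec}_{k\Lambda}$ is $F$-invariant. So after replacing $\Lambda$ by $k\Lambda$,
the category $\cS$ has an $F$-invariant unitary symmetry with trivial signs.

\sn
{\it Step 7: return to $\cC$.} The equivariantization $\cS^F$ is a finitely generated
symmetric $C^*$-tensor category with trivial signs. By [DR], $\cS^F\simeq\Rep K$ for a
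compact Lie group $K$.

The assignment $Y\mapsto Y\otimes Q'$ is a unitary tensor functor from $\cS^F$ to the
$Q'$-bimodules, that is, to $\cC$. No $f\ne e$ lies in $\cS$, because $\Lambda$ is
torsion free. Hence $\Hom_\M(Y,Y'\otimes Q')=\Hom_\M(Y,Y')$ for $Y,Y'\in\cS$, and the
functor is fully faithful. Let $\B\subseteq\A$ be spanned by the matrix coefficients of
its image. Then $\B$ is a twist of $\cO(K)$.

Let $X\in\M$ be simple. Tensoring with an object of $\Rep K_0$ and passing to a
subobject, we can make $\psi^\fs\le C_0$. Tensoring with an element of $\Lambda$ does not
change $\psi^\fs$, and it brings the degree into a fixed finite set. Since $\psi$ is
proper, there are finitely many objects $X_j$ such that every simple $X$ is contained in
some $X_j\otimes Y$ with $Y\in\cS$.

Every simple $Q'$-bimodule is a summand of some $Q'\otimes X\otimes Q'$, and hence of
$$
(Q'\otimes X_j\otimes Q')\otimes_{Q'}(Q'\otimes Y\otimes Q').
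$$
The second factor lies in the image of $\cS^F$. So $\B$ has finite index. \qed

\medskip
We can now prove the main result.

\mn
{\bf Theorem 10.} {\it For a finitely generated $CQG$ algebra $\A$ the following are
equivalent.\\
(i) There is a finitely summable equivariant spectral triple on $\A$ such that
$\Gamma_D$ is finite dimensional.\\
(ii) There is an equivariant spectral triple on $\A$ such that $\Gamma_D$ is finite
dimensional and bicovariant.\\
(iii) $\A$ has a Hopf $\ast$-subalgebra of finite index which is a twist of $\cO(K)$ for
a compact Lie group $K$.\\
In this case $\A$ is of Kac type and $V(n)\le Cn^{\dim K}$. Moreover, there is a single
triple which satisfies (i) and (ii) and is $p$-summable for all $p>\dim K$.}

\mn
{\bf Proof.} Assume (i) or (ii). By Propositions 2 and 3, $\A$ is of Kac type and has a
proper finite dimensional unitary cocycle satisfying one of the hypotheses of
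Proposition 6. So there is a proper reduced cocycle, and Theorem 9 gives (iii).

Assume (iii), and let $\B$ be the subalgebra. For a corepresentation $U$ of $\B$, the
number $\Tr\varrho_U$ is the dimension of the corresponding $K$-module. The irreducible
constituents of $U^{\otimes n}$ have polynomially bounded dimensions, so
$\|\varrho_U\|^n$ is polynomially bounded. Thus $\varrho=1$ on $\B$. As the index is
finite, $\|\varrho_U\|$ is bounded on $\cC$. Taking tensor powers shows that $\A$ is of
Kac type.

The derived representations of $\mathrm{Lie}\,K$, together with the flip, define a
bicovariant unitary cocycle on $\Rep K$. We transport it to a cocycle $\eta:\B\to H$.
Then $\psi_\eta$ is the Casimir eigenvalue of $K$. Let $M=H\oplus\C e$ be the
$\B$-module with $eb=\varepsilon(b)e+\eta(b)$.

Let $\Phi:\A\to\B$ be the $h$-preserving conditional expectation. Multiplication is a
surjection $\B\otimes\A_{U_0}\to\A$ for some $U_0\in\cC$. It is equivariant and
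$\B$-linear, and it splits orthogonally, because the equivariant endomorphisms of its
domain form a finite dimensional $C^*$-algebra. So there are finitely many $a_j\in\A$
with $a=\sum_j\Phi(aa_j^*)a_j$ for all $a$. Consequently the functor
$\cdot\otimes_\B\A$ is exact, and it takes finite dimensional unitary modules to finite
dimensional unitary modules.

In $\C\otimes_\B\A$ let $w$ be the vector with
$\langle w,1\otimes a\rangle=\varepsilon(a)$. It is invariant, and
$(\id\otimes\Phi)w=1$. Lift it to $\hat w\in M\otimes_\B\A$ and put
$\hat\eta(a)=\hat wa-\varepsilon(a)\hat w$. This is a cocycle with values in the unitary
module $H\otimes_\B\A$. On $\B$ we have $(\id\otimes\Phi)\hat\eta=\eta+\partial v$ for
some $v\in H$. Hence $\psi_{\hat\eta}^{1/2}\ge\psi_\eta^{1/2}-C$ on the irreducible
corepresentations of $\B$.

Now use (\ref{tri}), the finiteness of the index, and Weyl's law for the Laplacian of
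$K$. They give
\begin{equation}\label{weyl}
\sum_{\psi_{\hat\eta}(U)\le t^2}d_U^2\le C(1+t)^{\dim K}.
\end{equation}
Since $\psi_{\hat\eta}(U)^{1/2}\le C\ell(U)$, it follows that $V(n)\le Cn^{\dim K}$. By
Proposition 6 there is a reduced cocycle which also satisfies (\ref{weyl}).
Proposition 8 then provides the required spectral triple. \qed

\bn
{\bf 6. Some examples}

\sn
{\bf Example 1.} {\it Quantum groups which satisfy the conditions}

Theorem 10 applies to all compact Lie groups and their cocycle twists. It also applies to
$SU_{-1}(2)$ and to the half-liberated orthogonal groups $O_n^*$. In these two cases the
elements of even degree form a Hopf $\ast$-subalgebra of index two. It is monoidally
equivalent to $\cO(SO(3))$ in the first case, and equal to $\cO(PU_n)$ in the second [BV].
Hence these quantum groups carry finite dimensional bicovariant calculi which are given by
finitely summable spectral triples.

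\bn
{\bf Example 2.} {\it Quantum groups which do not}

The $q$-deformations of compact semisimple Lie groups, $0<q<1$, are not of Kac type. By
Propositions 2 and 3, the one-forms of an equivariant spectral triple on them are never
finitely generated. This applies to the triples of [CP], [DLSSV] and [NT1].

The free quantum groups $O_n^+$, $n\ge3$, and $S_n^+$, $n\ge5$, are of Kac type but have
exponential growth. So they satisfy neither (i) nor (ii). Kac type and polynomial growth
together are not sufficient either. A group algebra satisfies (iii) if and only if the
group is virtually abelian, and this excludes the discrete Heisenberg group.

\bn
{\bf Example 3.} {\it The role of equivariance}

Let $\Sigma$ be any finitely generated group of isometries of $\R^n$. Let it act on
$L^2(\R^n)\otimes\bigwedge\C^n$, and let $D=\sum_j(-i\partial_j\hat\gamma_j+x_j\gamma_j)$
be the Bott--Dirac operator. Here $\gamma_j,\hat\gamma_j$ are the $2n$ standard
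anticommuting self-adjoint unitaries on $\bigwedge\C^n$. Then $D$ has compact resolvent and
is finitely summable. For $g\in\Sigma$, the operator $g^{-1}Dg-D$ is a constant linear
combination of the $\gamma_j$. So $\Gamma_D$ is a bicovariant FODC on $\C\Sigma$ of
dimension at most $n$. For $n=3$ the group $\Sigma$ can be free and nonabelian. Thus
Theorem 10 fails if only the calculus, and not the spectral triple, is required to be
covariant.

\bn
{\bf References}
{\small
\begin{list}{}{\leftmargin1.9cm\labelwidth1.7cm\labelsep0.2cm\itemsep0pt\parsep1pt}
\item[{[BV]}] T. Banica, R. Vergnioux, Invariants of the half-liberated orthogonal group,
Ann. Inst. Fourier 60 (2010).
\item[{[C]}] A. Connes, Noncommutative Geometry, Academic Press, 1994.
\item[{[CFK]}] F. Cipriani, U. Franz, A. Kula, Symmetries of L\'evy processes on compact
quantum groups, their Markov semigroups and potential theory, J. Funct. Anal. 266 (2014).
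\item[{[CL]}] A. Connes, G. Landi, Noncommutative manifolds, the instanton algebra and
isospectral deformations, Comm. Math. Phys. 221 (2001).
\item[{[CP]}] P. S. Chakraborty, A. Pal, Equivariant spectral triples on the quantum
$SU(2)$ group, K-Theory 28 (2003).
\item[{[DFSW]}] M. Daws, P. Fima, A. Skalski, S. White, The Haagerup property for locally
compact quantum groups, J. reine angew. Math. 711 (2016).
\item[{[DLSSV]}] L. D\c abrowski, G. Landi, A. Sitarz, W. van Suijlekom, J. C. V\'arilly,
The Dirac operator on $SU_q(2)$, Comm. Math. Phys. 259 (2005).
\item[{[DR]}] S. Doplicher, J. E. Roberts, A new duality theory for compact groups,
Invent. Math. 98 (1989).
\item[{[DS]}] L. D\c abrowski, A. Sitarz, Dirac operator on the standard Podle\'s quantum
sphere, Banach Center Publ. 61 (2003).
\item[{[DY]}] K. De Commer, M. Yamashita, Tannaka--Krein duality for compact quantum
homogeneous spaces I, Theory Appl. Categ. 28 (2013).
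\item[{[EGNO]}] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, Tensor Categories,
Amer. Math. Soc., 2015.
\item[{[IK]}] M. Izumi, H. Kosaki, On a subfactor analogue of the second cohomology,
Rev. Math. Phys. 14 (2002).
\item[{[K]}] B. Kleiner, A new proof of Gromov's theorem on groups of polynomial growth,
J. Amer. Math. Soc. 23 (2010).
\item[{[KS]}] A. Klimyk, K. Schm\"udgen, Quantum Groups and Their Representations,
Springer, 1997.
\item[{[L]}] P. Li, Harmonic sections of polynomial growth, Math. Res. Lett. 4 (1997).
\item[{[NT1]}] S. Neshveyev, L. Tuset, The Dirac operator on compact quantum groups,
J. reine angew. Math. 641 (2010).
\item[{[NT2]}] S. Neshveyev, L. Tuset, Compact Quantum Groups and Their Representation
Categories, Soc. Math. France, 2013.
\item[{[NY]}] S. Neshveyev, M. Yamashita, A few remarks on the tube algebra of a monoidal
category, Proc. Edinb. Math. Soc. 61 (2018).
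\item[{[PSV]}] S. Popa, D. Shlyakhtenko, S. Vaes, Cohomology and $L^2$-Betti numbers for
subfactors and quasi-regular inclusions, Int. Math. Res. Not. (2018).
\item[{[S1]}] K. Schm\"udgen, Commutator representations of differential calculi on the
quantum group $SU_q(2)$, J. Geom. Phys. 31 (1999).
\item[{[S2]}] K. Schm\"udgen, Commutator representations of covariant differential calculi
on quantum groups, Lett. Math. Phys. 59 (2002).
\item[{[So]}] P. M. So\l tan, Quantum Bohr compactification, Illinois J. Math. 49 (2005).
\item[{[ST]}] Y. Shalom, T. Tao, A finitary version of Gromov's polynomial growth theorem,
Geom. Funct. Anal. 20 (2010).
\item[{[W]}] S. L. Woronowicz, Differential calculus on compact matrix pseudogroups
(quantum groups), Comm. Math. Phys. 122 (1989).
\item[{[Wo]}] J. A. Wolf, Spaces of Constant Curvature, McGraw-Hill, 1967.
\end{list}}

\end{document}
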